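\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}{Fact}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Rt}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\HB}{\overline{\mathcal{H}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ldim}{\mathrm{Ldim}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\DKL}{D_{\mathit{KL}}}

\begin{document}
\title{The Mistake Bound of Private Online Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}
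\maketitle

\begin{abstract}
We determine how the worst-case number of mistakes of a differentially private online learner grows with the Littlestone dimension $d$. Against an oblivious adversary it is $d^{3/2}/\eps$ up to logarithmic factors, where the exponent was known only to lie between $1$ and $9.5$. Against an adaptive adversary it is $2^{(1/2+o(1))d}$. This answers two questions of Lyu.
\end{abstract}

\section{Introduction}

Littlestone's theorem gives the exact price of learning from a stream. If the examples are labeled by a concept from a class of Littlestone dimension $d$, then $d$ mistakes are necessary and sufficient for a deterministic learner, however long the stream is and however the examples are chosen~\cite{Lit88}. Now suppose that each example belongs to a person, that the learner publishes its current hypothesis in each of $T$ rounds, and that the whole sequence of hypotheses must be $(\eps,\delta)$-differentially private.

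How many mistakes does privacy cost? Golowich and Livni~\cite{GL21} gave a learner whose mistake bound is logarithmic in $T$ and doubly exponential in $d$. Lyu~\cite{Lyu25} reduced this to $\tilde O(d^{9.5}\log T\log(1/\delta)/\eps)$. Both bounds are for an {\em oblivious} adversary, who fixes the stream in advance. Lyu asked for the tight bound in this setting. He also asked whether an {\em adaptive} adversary, who reacts to the published hypotheses, can force a number of mistakes exponential in $d$.

We answer both questions. Throughout, $0<\eps\le1$ and $0<\delta\le 1/2$, mistakes are counted in expectation, and $\tilde O(\cdot)$ hides factors polylogarithmic in $T$, in $1/\delta$ and in its argument.

\begin{theorem}[Oblivious Adversaries]
\label{thm:main-obl}
Every class of Littlestone dimension $d$ has an $(\eps,\delta)$-differentially private online learner that makes $\tilde O(d^{3/2}/\eps)$ mistakes on every realizable stream. For every large $d$ there is a class of Littlestone dimension $d$ on which, for $\delta\le(\eps/d)^4$, every such learner makes
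$$\Omega\left(\min\left\{T,\ \frac{d^{3/2}}{\eps\log(d/\eps)}\right\}\right)$$
mistakes on some realizable stream.
\end{theorem}

Against an adaptive adversary a second parameter matters: the dual VC dimension $v$ of the class.

\begin{theorem}[Adaptive Adversaries]
\label{thm:main-ad}
Let $\HH$ be any class of Littlestone dimension $d$ and dual VC dimension $v\ge2$. Then $\HH$ has an adaptively $(\eps,\delta)$-differentially private online learner that makes $\tilde O(d^{3/2}\sqrt v/\eps)$ mistakes against every realizable adaptive adversary. If $\delta\le\eps^4/T^2$, then every such learner can be forced to make $\min\{v,T\}^{1/2-o(1)}$ mistakes.
\end{theorem}

One always has $v<2^{d+1}$~\cite{Ass83}, and $v=2^d$ occurs. So for constant $\eps$, with $T\ge2^d$ and $1/\delta\ge T^3$ both at most $2^{O(d)}$, the worst-case mistake bound against adaptive adversaries is $2^{(1/2+o(1))d}$. For the same parameters the bound is polynomial in $d$ against oblivious adversaries. It is also polynomial if the learner publishes no hypotheses and only gives each person a prediction~\cite{KMM23}. These are the two separations that Lyu anticipated.

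\paragraph{Where the Exponents Come From.}
Dwork and Rothblum~\cite{DR16} treat privacy loss as a subgaussian random variable whose mean is quadratic in its spread. In their accounting, $k$ adaptively chosen draws, each with loss at most $\eta$, cost about $\eta\sqrt k$ in total. We use this to run the halving algorithm privately.

The learner works in $\tilde O(d)$ phases. In each phase it publishes the majority vote of $m$ hypotheses drawn from an exponential mechanism~\cite{MT07} with parameter $\eta$. About $1/\eta$ mistakes reduce the total weight of the hypotheses by a constant factor. Concentration allows $\eta\approx\eps/\sqrt{dm}$, so there are about $d\cdot\sqrt{dm}/\eps$ mistakes in all. A vote that must be representative on a fixed stream needs $m\approx\log T$. A vote that must be representative everywhere needs $m\approx v$.

Three further ingredients turn this calculation into the two theorems.
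\begin{itemize}
\item {\bf Sampling from an Infinite Class.} The candidates of the exponential mechanism depend on the data, so the privacy loss can be infinite. We weight hypotheses so that candidates present for only one of two neighboring inputs have negligible mass. The rest of the loss is bounded and composes as in~\cite{DR16}.
\item {\bf A Moving Target.} For the oblivious lower bound we give each of $2^d$ concepts a hidden quality, and we redraw half of the qualities in each of $d/2$ stages. Some concept is correct throughout, but what the learner finds in one stage is soon out of date. It must therefore search $\Omega(d)$ times in nearly orthogonal directions, and this costs $\sqrt d$ times as much as one search.
\item {\bf Examples That Look Uniform.} For the adaptive lower bound we build examples that are nearly uniform given everything published so far. To build them the adversary must give up some of the concepts that are still correct. We charge these concepts to information leaked by the learner, and we show that $n$ private examples leak only about $n^2$ bits.
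\end{itemize}

\begin{remark}
Both lower bounds allow the learner to publish arbitrary hypotheses. The second uses privacy against adaptive adversaries, the standard requirement in that setting~\cite{JRSS23}. We do not determine the logarithmic factors or the $o(1)$ term. In particular our upper bound is quadratic in $\log(1/\delta)$, where that of~\cite{Lyu25} is linear. Running time is not considered.
\end{remark}

\subsection{Recent Developments}

\paragraph{Upper Bounds.}
For $N$ experts, one of them perfect, Asi, Feldman, Koren and Talwar~\cite{AFKT23} combine the sparse vector technique with the exponential mechanism and obtain regret $\tilde O(\log^{3/2}N/\eps)$. Our phases follow their template, and Theorem~\ref{thm:obl} shows that their exponent is optimal. Halving by a majority of $O(\log T)$ private draws is due to Lyu~\cite{Lyu25}, and sparsifying a vote by the dual VC dimension is due to Moran and Yehudayoff~\cite{MY16}. For adaptive adversaries, Li, Wang and Ye~\cite{LWY25} prove a bound logarithmic in $T$ and doubly exponential in $d$, and Lyu suggests that $2^{O(d)}$ should be attainable.

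For PAC learning, Moran and Yan~\cite{MY26} recently reached sample complexity nearly linear in $d$, using an exponential mechanism on a data-dependent candidate set. Our sampler is of this kind, and like~\cite{GGKM21,Lyu25} it takes its candidates from Littlestone's optimal algorithm. We claim nothing new about PAC learning. We construct the sampler in full because the online analysis compares its normalizing constants on different samples.

\paragraph{Lower Bounds.}
Earlier lower bounds for private online learning~\cite{CLN24,DSS24,LWY24,San26} chiefly concern the growth in $T$; we know of none with an exponent of $d$ above one. Li and Ye~\cite{LY26} prove a regret lower bound of about $\sqrt T$ for realizable experts against adaptive adversaries. There the algorithm must name an expert in each round, whereas a learner may publish any function of all the experts' advice.

Our proofs descend from the fingerprinting method~\cite{BUV14,DSS15}. The rate in Theorem~\ref{thm:main-obl} mirrors the $\sqrt k\log N$ bound of Steinke and Ullman~\cite{SU17} for selecting $k$ of $N$ items, and embedding many selections in one stream is an idea of~\cite{JRSS23}. We also use the hybrid argument of~\cite{BNS16}, density-restoring partitions~\cite{GPW17}, and the spread lemma~\cite{ALWZ21,FKNP21}. The last two were combined, for lifting theorems, in~\cite{LMM22}.

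\section{Preliminaries}

\paragraph{Divergence.}
Distributions $P$ and $P'$ are {\em $(\eps,\delta)$-indistinguishable} if $P(E)\le e^\eps P'(E)+\delta$ and $P'(E)\le e^\eps P(E)+\delta$ for all events $E$. A mechanism is $(\eps,\delta)$-differentially private (DP) if its outputs on inputs that differ in one row are $(\eps,\delta)$-indistinguishable. The {\em privacy loss} of an outcome $o$ is $\ln(P(o)/P'(o))$. Entropy $H$, mutual information $I$ and $\DKL$ are in nats. For a random vector $A$ we write $\|A\|$ for its Euclidean length and $\|A\|_{L^s}$ for the $L^s$ norm of that length.

The next lemma combines Theorem~3.5 and Lemmas~2.1 and~2.2 of~\cite{DR16}.

\begin{lemma}[Concentrated Composition~\cite{DR16}]
\label{lem:cdp}
Suppose a process makes at most $k$ draws $o_j\sim P_j$. Suppose that $P_j$ and a second distribution $P'_j$ are determined by the past, have the same finite support, and satisfy $|\ln(P_j/P'_j)|\le\eta\le1$. Then, given the past, the loss $\ln(P_j(o_j)/P'_j(o_j))$ has mean at most $\eta(e^\eta-1)/2\le\eta^2$ and is $\eta$-subgaussian about its mean. The total loss exceeds $k\eta^2+\eta\sqrt{2k\ln(1/\beta)}$ with probability at most $\beta$.
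\end{lemma}

\begin{fact}[AboveThreshold; {\cite[Theorem 3.23]{DR14}}]
\label{fact:svt}
Add Laplace noise of scale $4/\eps$ to a threshold and independent Laplace noise of scale $8/\eps$ to each of a sequence of numbers. Stop at the first noisy number that reaches the noisy threshold. If every number changes by at most $1$, the probability of each outcome changes by a factor of at most $e^{\eps/2}$.
\end{fact}

The lower bounds use privacy only through the following standard inequality.

\begin{lemma}[Comparing Expectations]
\label{lem:compare}
Let $A,A'$ be real random variables with $(\eps,\delta)$-indistinguishable laws, and let $\Ex A'=0$. Then for $s\in\{2,\infty\}$,
$$\Ex A\le2\eps\,\Ex|A'|+\delta^{1-1/s}\left(\|A\|_{L^s}+\|A'\|_{L^s}\right).$$
\end{lemma}

\begin{proof}
Let $p,p'$ be the densities of the two laws with respect to a common measure. Pointwise,
$$|p-p'|\le(e^\eps-1)p'+(p-e^\eps p')_++(e^{-\eps}p'-p)_+ .$$
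The last two terms have mass at most $\delta$ and are bounded by $p$ and $p'$ respectively. Integrate $|a|$ against this inequality, and use H\"older's inequality and $e^\eps-1\le2\eps$.
\end{proof}

\subsection{Private Online Learning}

Let $\HH\subseteq\{\pm1\}^X$. A complete binary tree with internal nodes labeled by points of $X$ is {\em shattered} if every root-to-leaf sequence of labeled points is consistent with some member of $\HH$. The {\em Littlestone dimension} $\Ldim(\HH)$ is the largest depth of a shattered tree, with $\Ldim(\emptyset)=-1$. It is at least the VC dimension. The {\em dual VC dimension} is the largest $v$ such that some $v$ members of $\HH$ take all $2^v$ sign patterns as $x$ ranges over $X$.

The {\em experts class} $\mathcal E_N$ consists of the $N$ coordinate functions on $\{\pm1\}^N$. It has Littlestone dimension $\lfloor\log_2N\rfloor$ and dual VC dimension $N$. The {\em dummy} example $((1,\dots,1),1)$ is consistent with every expert.

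In round $t=1,\dots,T$ the learner publishes $h_t:X\to\{\pm1\}$ and then receives $(x_t,y_t)$. It makes a mistake if $h_t(x_t)\ne y_t$. An {\em oblivious} adversary fixes the stream in advance. An {\em adaptive} adversary chooses $(x_t,y_t)$ knowing $h_1,\dots,h_{t-1}$, and a {\em strongly adaptive} one knows $h_t$ as well. An adversary is {\em realizable} if its stream is always consistent with some member of $\HH$.

\begin{definition}[Privacy of an Online Learner]
A learner is $(\eps,\delta)$-DP if the map from streams to $(h_1,\dots,h_T)$ is $(\eps,\delta)$-DP. For adaptive privacy~\cite{JRSS23}, an adaptive adversary may, in at most one round of its choice, submit two examples in place of one. The learner receives the first in world $0$ and the second in world $1$. The learner is {\em adaptively $(\eps,\delta)$-DP} if the adversary's views (its coins and the hypotheses) in the two worlds are always $(\eps,\delta)$-indistinguishable. Neither definition assumes realizability.
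\end{definition}

\subsection{Gaussian Random Variables}

\begin{fact}[Gaussian Inequalities; see, e.g.,~\cite{BLM13}]
\label{fact:gauss}
Let $\theta\sim\N(0,\sigma^2\Id)$, and let $f$ be smooth and bounded, with bounded gradient. Then:
\begin{enumerate}
\item (Integration by parts) $\Ex[\theta f(\theta)]=\sigma^2\Ex\nabla f(\theta)$.
\item (Poincar\'e) $\mathrm{Var}f(\theta)\le\sigma^2\Ex\|\nabla f(\theta)\|^2$.
\item (Log-Sobolev) If $f>0$, then $\Ex[f\ln(f/\Ex f)]\le\frac{\sigma^2}2\Ex[\|\nabla f\|^2/f]$.
\end{enumerate}
\end{fact}

The next fact holds because the Gaussian maximizes entropy for a given covariance.

\begin{fact}[Divergence and Moments]
\label{fact:kl}
If $\mu$ has mean $u$ and covariance eigenvalues $\alpha_i$, then
$$2\DKL(\mu\|\N(0,\Id))\ge\|u\|^2+\sum_i(\alpha_i-1-\ln\alpha_i).$$
\end{fact}

\section{Private Halving: Construction and Properties}

In this section we prove both upper bounds.

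\begin{theorem}[Private Halving]
\label{thm:upper}
Let $\HH$ have Littlestone dimension $d\ge1$ and dual VC dimension at most $v$, where $v,T\ge2$. For every odd $m$ there is an adaptively $(\eps,\delta)$-DP learner with the following guarantee. Put $\ell=\ln(2dm/(\eps\delta))$. The expected number of mistakes is
$$O\left(\frac{d^{3/2}\ell^2\sqrt m+d\,\ell\log T}{\eps}\right)$$
against realizable oblivious adversaries if $m\ge C_1\log T$, and against realizable strongly adaptive adversaries if $m\ge C_1(v\log v+\log T)$. Here $C_1$ is a universal constant.
\end{theorem}

Write $\err_S(g)$ for the number of examples in $S$ that $g$ mislabels. The learner uses the following sampler, which is constructed in Section~\ref{sec:sampler}. Below, $C_0\ge2$ is a universal integer constant.

\begin{lemma}[Sampler]
\label{lem:sampler}
Let $n_0\ge1$ be an integer and $\eta,\gamma\in(0,1]$. Put $D=n_0+C_0d(d+1)$ and $\Lambda=2(D+1)/\gamma$. There is a class $\HB$ of dual VC dimension $O(v\log v)$, and for each sequence $S$ of at most $n_0$ examples a finitely supported distribution $P_S$ on $\HB$ and a number $Z_S$, such that:
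\begin{enumerate}
\item If $|\err_S(g)-\err_{S'}(g)|\le1$ for all $g$, then $P_S$ and $P_{S'}$ are within total variation $\gamma$ of distributions $\tilde P$ and $\tilde P'$ that have the same finite support and satisfy $|\ln(\tilde P/\tilde P')|\le\eta$.
\item $Z_S\le\Lambda^{3d}$, and $Z_S\ge1$ if $S$ is consistent with a member of $\HH$.
\item If $S'$ is $S$ followed by $E$, then $Z_{S'}\le Z_S\cdot\left(\Ex_{g\sim P_S}[e^{-\eta\,\err_E(g)/2}]+\gamma\right)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $n_0=\lceil Ce^{4\ell}\rceil$ for a large constant $C$, let $\gamma=\delta/(16n_0)$, and let $\Lambda$ be as in Lemma~\ref{lem:sampler}. Set
$$K=\lfloor48d\ln\Lambda\rfloor+1,\qquad\eta=\frac{\eps}{4\sqrt{2Km\ln(2/\delta)}},\qquad q=\lceil2/\eta\rceil,\qquad b=\frac8\eps\ln(2T^2).$$
We have $\ln\Lambda=O(\ell+\ln C)$, so $Km$ and $Kq$ are $O(d^{3/2}m(\ell+\ln C)^2/\eps)$. Fix $C$ so that both are at most $n_0$. Then $K=O(d\ell)$.

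\paragraph{The Learner.}
It keeps a sequence $S$, initially empty, and runs at most $K$ phases of the following form.
\begin{enumerate}
\item Draw $m$ independent hypotheses from $P_S$, and let $h$ be their majority vote.
\item Publish $h$ in every round of the phase. After each round, pass the number of mistakes made so far in the phase to a copy of AboveThreshold, fresh for this phase, with threshold $q+2b$. The phase ends when that copy stops.
\item Append to $S$ the first $q$ examples of the phase that $h$ mislabeled, or all of them if there are fewer.
\end{enumerate}
If $K$ phases end, the learner keeps publishing its last hypothesis.

\paragraph{Privacy.}
Fix the coins of an adversary in the privacy game; it may be strongly adaptive. Add all draws and all phase boundaries to its view. A view then determines the streams in both worlds, and hence the stored sequences $S^0,S^1$ at each time. These differ by at most one insertion and one deletion, so Item~1 of Lemma~\ref{lem:sampler} applies to them. Modify the two worlds by making every draw from the corresponding $\tilde P$ or $\tilde P'$. This moves the law of the view in each world by at most $Km\gamma\le\delta/16$ in total variation.

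In the modified worlds, the probability of a view is a product with one factor for each draw and one for each copy of AboveThreshold. The latter factors are equal in the two worlds, except in the phase where the streams differ. By Fact~\ref{fact:svt} that phase contributes at most $\eps/2$ to the privacy loss. By Lemma~\ref{lem:cdp}, except with probability $\delta/2$ the draws contribute at most
$$Km\eta^2+\eta\sqrt{2Km\ln(2/\delta)}\le\eps/4+\eps/4 .$$
The same holds with the worlds exchanged, so the modified views are $(\eps,\delta/2)$-indistinguishable. Since $\delta/2+(1+e^\eps)\delta/16\le\delta$, the true views are $(\eps,\delta)$-indistinguishable.

\paragraph{Mistakes.}
Except with probability $1/T$, all of the at most $2T$ Laplace variables have magnitude at most $b$. In that case every phase has at most $q+4b+1$ mistakes, and every phase that ends has at least $q$.

Except with probability $1/T$, it also holds in every phase that
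\begin{equation}
\label{eq:vote}
\Pr_{g\sim P_S}[g(x)=h(x)]\ge1/4\quad\text{for every point $x$ of the stream.}
\end{equation}
Indeed, it suffices that the empirical frequency of $g(x)=1$ among the $m$ draws is within $1/4$ of its probability. For an oblivious adversary this follows from Hoeffding's inequality and a union bound over $T$ points and at most $T$ phases. For the larger value of $m$ it holds for all $x\in X$ at once, by uniform convergence for VC classes~\cite{BLM13}, because the sets $\{g\in\HB:g(x)=1\}$ have VC dimension $O(v\log v)$.

Assume both events, and consider a phase that ends. Let $E$ be the $q$ examples it appends, and put $Y(g)=\err_E(g)/q\in[0,1]$. By~\eqref{eq:vote}, $\Ex_{P_S}Y\ge1/4$. Since $\eta q/2\ge1$ and $e^{-y}\le1-y/2$ on $[0,1]$, Item~3 of Lemma~\ref{lem:sampler} shows that the phase multiplies $Z_S$ by at most $7/8+\gamma\le15/16$. By Item~2, at most $48d\ln\Lambda<K$ phases end. The expected number of mistakes is therefore at most $K(q+4b+1)+2$, as claimed.
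\end{proof}

\subsection{Sampling from a Littlestone Class}
\label{sec:sampler}

Choose $C_0$ so that every set system of VC dimension at most $d$ has, for every distribution on a finite set, a $\frac13$-net of size at most $C_0d$~\cite{BEHW89}. Let $\HB$ consist of the functions $c:X\to\{\pm1\}$ that agree with some member of $\HH$ on each set of at most $C_0d$ points. Since $C_0d\ge d+1$, a tree of depth $d+1$ shattered by $\HB$ would be shattered by $\HH$. Hence $\Ldim(\HB)=d$.

For a function $c$ and a finite set $R\subseteq X$, let $V(c,R)$ be the set of members of $\HB$ that agree with $c$ on $R$. For $c\notin\HB$, fix a set $R(c)$ of at most $C_0d$ points with $V(c,R(c))=\emptyset$.

\begin{definition}[Rank]
The {\em rank} of $c\in\HB$ is
$$r(c)=\min_R\ \big(2\,\Ldim(V(c,R))+|R|\big),$$
and $R(c)$ is a fixed minimizer.
\end{definition}

Taking $R=\emptyset$ shows that $0\le|R(c)|\le r(c)\le2d$. The point of the definition is that few functions near $c$ have rank close to that of $c$.

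\begin{claim}
\label{claim:local}
For $c\in\HB$ and an integer $i\ge0$, the class $\{g\in V(c,R(c)):r(g)\ge r(c)-i\}$ has Littlestone dimension at most $i$. In particular, every $g\ne c$ in $V(c,R(c))$ has $r(g)<r(c)$.
\end{claim}

\begin{proof}
Write $R=R(c)$ and $V=V(c,R)$, and suppose the class shatters a tree of depth $j$. Take a branch with point set $R'$ and a member $g$ of the class consistent with it. Then $V(g,R\cup R')$ is a subclass of $V$ consistent with the branch, and
$$2\,\Ldim(V(g,R\cup R'))\ge r(g)-|R|-j\ge2\,\Ldim(V)-i-j .$$
Attaching a shattered tree below each branch gives $\Ldim(V)\ge j+\Ldim(V)-(i+j)/2$, so $j\le i$. For $i=0$ the class is a singleton, and it contains $c$.
\end{proof}

\begin{claim}
\label{claim:centers}
For each $S$ of length at most $n_0$ there is a set $\mathcal C(S)\subseteq\HB$ such that:
\begin{enumerate}
\item[(a)] every $g\in\HB$ agrees with some $c\in\mathcal C(S)$ on the points of $S$ and on $R(c)$;
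\item[(b)] every subset of $\mathcal C(S)$ of Littlestone dimension at most $i$ has at most $(D+1)^i$ members.
\end{enumerate}
\end{claim}

\begin{proof}
We build a decision tree that queries an unknown $g\in\HB$. It first queries the points of $S$, and then repeats the following step. Let $V\ne\emptyset$ be the set of members of $\HB$ consistent with the answers so far. For each $x$, let $c(x)$ be a label $y$ maximizing $\Ldim(\{g\in V:g(x)=y\})$. Query $R(c)$. If all answers agree with $c$, stop and call $c$ the {\em center} of this leaf. Branches followed by no member of $\HB$ are discarded. Let $\mathcal C(S)$ be the set of centers.

The two restrictions of $V$ at a point cannot both have dimension $\Ldim(V)$. So an answer that disagrees with $c$ lowers the dimension, there are at most $d+1$ steps, and the depth is at most $D$. Stopping is possible only if $c\in\HB$. This proves~(a).

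The function $c$ agrees with all earlier answers, because the opposite restrictions are empty. Thus each center reaches its own leaf. A class of dimension at most $i$ reaches at most $\sum_{j\le i}\binom Dj\le(D+1)^i$ leaves of a tree of depth $D$~\cite{Bha21}: one of its two restrictions at the root has dimension at most $i-1$, and induction applies. This proves~(b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sampler}]
Put
$$w_S(g)=\Lambda^{r(g)}e^{-\eta\,\err_S(g)/2},\qquad Z_S=w_S(\mathcal C(S)),$$
and let $P_S=w_S/Z_S$ on $\mathcal C(S)$. We first show that for any $S$ and $S'$ of length at most $n_0$,
\begin{equation}
\label{eq:dominate}
w_S\big(\mathcal C(S')\setminus\mathcal C(S)\big)\le\gamma Z_S .
\end{equation}
Assign each $g\in\mathcal C(S')\setminus\mathcal C(S)$ to a center $c\in\mathcal C(S)$ as in~(a). By Claim~\ref{claim:local}, $r(g)=r(c)-i$ for some $i\ge1$, and then $w_S(g)=\Lambda^{-i}w_S(c)$. By Claim~\ref{claim:local} and~(b) for $S'$, at most $(D+1)^i$ functions $g$ share a given $c$ and $i$. The weight assigned to $c$ is thus at most $w_S(c)\sum_{i\ge1}(\gamma/2)^i\le\gamma w_S(c)$, which proves~\eqref{eq:dominate}.

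For Item~1, normalize $w_S$ and $w_{S'}$ on $\mathcal C(S)\cup\mathcal C(S')$. The total variation bounds follow from~\eqref{eq:dominate}. The weights, and hence the normalizers, differ by factors of at most $e^{\eta/2}$. For Item~2, there are at most $(D+1)^d\le\Lambda^d$ centers, each of weight at most $\Lambda^{2d}$. If $S$ is consistent with a member of $\HH$, then by~(a) some center makes no error on $S$. For Item~3, $w_{S'}\le w_S$ gives
$$Z_{S'}\le w_{S'}(\mathcal C(S))+w_S\big(\mathcal C(S')\setminus\mathcal C(S)\big),$$
and we apply~\eqref{eq:dominate}.

It remains to bound the dual VC dimension. Suppose $c_1,\dots,c_u\in\HB$ take all sign patterns on a set $X'$ of $2^u$ points. For any distribution on $X'$, take a $\frac13$-net for the sets $\{x:h(x)\ne c_j(x)\}$, $h\in\HH$. Some $h\in\HH$ agrees with $c_j$ on the net, and so disagrees with it with probability at most $1/3$. By the minimax theorem and Hoeffding's inequality, $c_j$ equals on $X'$ a majority of $O(u)$ members of $\HH$. Hence $O(u^2)$ members of $\HH$ distinguish all points of $X'$. The Sauer--Shelah lemma gives $2^u\le(O(u^2))^v$, so $u=O(v\log v)$.
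\end{proof}

\section{Oblivious Adversaries}

We show that the factor $\sqrt d$ paid for composition cannot be avoided.

\begin{theorem}[Oblivious Lower Bound]
\label{thm:obl}
Let $d$ be sufficiently large, $N=2^d$ and $\delta\le(\eps/d)^4$. Every $(\eps,\delta)$-DP learner for $\mathcal E_N$ makes $\Omega(\min\{T,d^{3/2}/(\eps\ln(d/\eps))\})$ expected mistakes on some realizable stream.
\end{theorem}

The proof uses the following lemma, proved in Section~\ref{sec:correlation}. Its dimension $M$ will be exponential in $d$. What matters is that $L$ need only be logarithmic in $M$, so that $\delta$ need not be exponentially small.

\begin{lemma}[Correlation with a Gaussian Mean]
\label{lem:corr}
Let $\M$ be an $(\eps,\delta)$-DP mechanism that takes $n$ rows in $\Rt^M$ and outputs one of finitely many odd smooth functions $G:\Rt^M\to[-1,1]$ with bounded gradients. Suppose that for every input and every $u\in\Rt^M$ we have $\Ex\|\nabla G(u)\|^2\le\Gamma^2$ over the coins of $\M$. Let $\theta\sim\N(0,\sigma^2\Id)$, and given $\theta$ let the rows be independent $\N(\theta,\Id)$. Then for every integer $L\ge0$,
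$$\Ex\,G(\theta)\le3\eps n\sigma^2\Gamma+4\delta nL+\Gamma\sigma\sqrt M\,e^{-L/(1+n\sigma^2)} .$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:obl}]
If $T<d$, a random branch of a shattered tree forces $T/2$ mistakes. Otherwise let $k=\lfloor d/2\rfloor$, let $c>0$ be a small constant, and let $n$ be the largest multiple of $k$ that is at most $\min\{T,cd^{3/2}/(\eps\ln(d/\eps))\}$. For large $d$, $n$ is at least half of this minimum. Split the first $n$ rounds into $k$ equal {\em stages}, and send dummies afterwards.

\paragraph{The Stream.}
Put $\sigma^2=8\ln(2n)/d$ and $M=kN$. Draw $\theta$ and rows $z_1,\dots,z_n$ in $\Rt^{[k]\times[N]}$ as in Lemma~\ref{lem:corr}. Each expert $i$ has a pointer $\pi_j(i)$ in stage $j$, with $\pi_1(i)=1$. For $j\ge2$, an independent fair coin decides whether $\pi_j(i)=\pi_{j-1}(i)$ or the expert is {\em renewed}, in which case $\pi_j(i)=j$. For $u\in\Rt^M$ let $u^{(j)}\in\Rt^N$ have coordinates $u(\pi_j(i),i)$. In round $t$ of stage $j$, the label $y_t$ is a fresh uniform sign and
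$$x_t=y_t\cdot\sign\big(z_t^{(j)}\big).$$

Let $a=\sqrt{2\ln(2n)}=\sigma\sqrt d/2$. Expert $i$ is always correct if it is never renewed, $\theta(1,i)\ge a$, and $z_t(1,i)-\theta(1,i)>-a$ for all $t$. These events are independent. For large $d$ their probabilities are at least $2^{1-k}$, $2^{-d/4}$ and $1/2$. Different experts are independent too, so the stream fails to be realizable with probability at most $(1-2^{-3d/4})^N\le\exp(-2^{d/4})$.

\paragraph{The Learner's Advantage.}
For a hypothesis $h$ and $w\in\Rt^N$ define
$$\adv(h,w)=\Ex\big[y\cdot h(y\cdot\sign(w+\xi))\big],$$
where $y$ is a uniform sign and $\xi\sim\N(0,\Id)$. This function of $w$ is odd and smooth, with values in $[-1,1]$. Its gradient is $\Ex[\xi\,y\,h(y\cdot\sign(w+\xi))]$, which has length at most $1$. Let $F_j(u)$ be the average of $\adv(h_t,u^{(j)})$ over the rounds of stage $j$, and let $G=\frac1k\sum_jF_j$.

Given $\theta$ and the pointers, $h_t$ is independent of $(z_t,y_t)$. The expected number of mistakes in the first $n$ rounds is therefore $\frac n2(1-\Ex\,G(\theta))$. Regard the pointers and labels as coins of the mechanism that maps the rows to $G$. One row affects one example, so this mechanism is $(\eps,\delta)$-DP.

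\paragraph{Bounding $\Gamma$.}
Fix the rows and $u$, and let $g_j=\nabla F_j(u)$. This vector has length at most $1$ and is supported on the coordinates $(\pi_j(i),i)$. Let $j<j'$. Then $\langle g_j,g_{j'}\rangle$ is at most the length of the part of $g_j$ belonging to experts not renewed in stages $j+1,\dots,j'$. The vector $g_j$ is independent of these later renewals, so the expected squared length of that part is at most $2^{j-j'}$. Hence
$$\Ex\|\nabla G(u)\|^2\le\frac1{k^2}\sum_{j,j'}2^{-|j-j'|/2}\le\frac6k .$$

Apply Lemma~\ref{lem:corr} with $\Gamma=\sqrt{6/k}$ and $L=\lceil(1+n\sigma^2)\ln(100\,\Gamma\sigma\sqrt M)\rceil$. Its third term is at most $0.01$. Since $\ln(2n)\le2\ln(d/\eps)$, we have $n\sigma^2\le16c\sqrt d/\eps$, so its first term is $O(c)$. The logarithm in $L$ is $O(d\ln(d/\eps))$, so $nL=O(d^3/\eps^2)$ and its second term is $O(1/d)$. Thus $\Ex\,G(\theta)\le0.1$ for small $c$ and large $d$, and the learner makes at least $0.45n$ expected mistakes. Unrealizable streams account for at most $0.01n$ of these, so some realizable stream forces at least $0.44n$.
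\end{proof}

\subsection{Oblivious Adversaries: Bounding the Correlation}
\label{sec:correlation}

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
We move $\theta$ to an almost independent point by repeatedly drawing new rows and resampling $\theta$ from its posterior.

Put $\rho=n\sigma^2/(1+n\sigma^2)$, and let $\zeta$ denote a fresh standard Gaussian. Given the rows $Z=(z_1,\dots,z_n)$, with average $\bar z$, the law of $\theta$ is $\N(\rho\bar z,\sigma^2(1-\rho)\Id)$. Define
$$G_l(u)=\Ex_\zeta\,G\big(\rho^lu+\sigma\sqrt{1-\rho^{2l}}\,\zeta\big),\qquad\Phi_l(Z)=\Ex_\zeta\,G_l\big(\rho\bar z+\sigma\sqrt{1-\rho}\,\zeta\big).$$
Let $G=\M(Z)$, and let $Z'$ be a second set of rows, independent given $\theta$. Since $G$ and $\theta$ are independent given $Z$, we have $\Ex\,\Phi_l(Z)=\Ex\,G_l(\theta)$. Since $\rho^2/n+\sigma^2(1-\rho)=\sigma^2(1-\rho^2)$, we have $\Ex\,\Phi_l(Z')=\Ex\,G_{l+1}(\theta)$. Therefore
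$$\Ex\,G_l(\theta)-\Ex\,G_{l+1}(\theta)=\sum_{t=1}^n\Ex A_t,\qquad A_t=\phi_t(z_t)-\phi_t(z'_t),$$
where $\phi_t(z)=\Phi_l(z'_1,\dots,z'_{t-1},z,z_{t+1},\dots,z_n)$.

Define $\phi'_t$ and $A'_t$ in the same way, but from the output of $\M$ on $Z$ with row $t$ set to zero. By privacy, $A_t$ and $A'_t$ are $(\eps,\delta)$-indistinguishable, and both lie in $[-2,2]$. Given $\theta$ and $\phi'_t$, the rows $z_t$ and $z'_t$ are independent $\N(\theta,\Id)$. So $\Ex A'_t=0$, and by the Poincar\'e inequality
$$\Ex(A'_t)^2\le2\,\Ex\|\nabla\phi'_t(z_t)\|^2\le2\left(\rho^{l+1}\Gamma/n\right)^2 .$$
The last step holds because $\nabla\phi'_t(z_t)$ is $\rho^{l+1}/n$ times an average of gradients of the output function, at points independent of the coins of $\M$. Lemma~\ref{lem:compare} with $s=\infty$ now gives $\Ex A_t\le3\eps\rho^{l+1}\Gamma/n+4\delta$. Summing over $t$ and over $l<L$, and using $\rho/(1-\rho)=n\sigma^2$, we get
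$$\Ex\,G(\theta)-\Ex\,G_L(\theta)\le3\eps n\sigma^2\Gamma+4\delta nL .$$
Finally, $G_L(0)=0$ because $G$ is odd. Condition on $\theta$ and $Z$ and integrate the gradient along the segment from $0$ to $\theta$. This gives $\Ex\,G_L(\theta)\le\rho^L\Gamma\,\Ex\|\theta\|\le\rho^L\Gamma\sigma\sqrt M$, and $\rho\le e^{-1/(1+n\sigma^2)}$.
\end{proof}

\section{Adaptive Adversaries}

We now show that the factor $\sqrt v$ is necessary as well, for every class.

\begin{theorem}[Adaptive Lower Bound]
\label{thm:ad}
Let $\HH$ have dual VC dimension $v$, let $N=\min\{v,T\}$ be sufficiently large, and let $\delta\le\eps^4/T^2$. For every adaptively $(\eps,\delta)$-DP learner, some realizable adaptive adversary forces at least
$$\sqrt N\cdot\min\{\sqrt N,1/\eps\}\cdot\exp\left(-O\big(\sqrt{\log N\log\log N}\big)\right)$$
expected mistakes.
\end{theorem}

The adversary disguises its examples by means of the following lemma, proved in Section~\ref{sec:disguise}.

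\begin{lemma}[Disguising a Random Set]
\label{lem:disguise}
For large $N$ there is a number $1\le\lambda=O(\log\log N)$ with the following property. For every random subset $Y$ of $[N]$ there are a function $W=W(Y)$, a {\em core} $F_W\subseteq Y$ determined by $W$, and a randomized map $Y\mapsto\hat Y\subseteq[N]$, such that:
\begin{enumerate}
\item $H(W)\le\lambda\,\Ex|F_W|+1$;
\item $\hat Y\supseteq Y\setminus F_W$ always;
\item the law of $\hat Y$ is within total variation $0.1$ of a uniformly random subset of $[N]$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ad}]
By restricting to $N$ concepts and $2^N$ points we may take $\HH=\mathcal E_N$. Set
$$\tau=4\sqrt{\ln N},\qquad\sigma^2=\frac{\tau}{16\sqrt\lambda},\qquad p=\Pr[\N(0,\sigma^2)\ge2\tau],\qquad B=\frac{pN}{\ln N},$$
and $n=\lfloor\min\{B,\sqrt B/\eps\}\rfloor$. Then $p=\exp(-\Theta(\tau\sqrt\lambda))$, so it suffices to force $n/5$ mistakes.

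\paragraph{The Adversary.}
Draw $\theta\sim\N(0,\sigma^2\Id)$ in $\Rt^N$ and rows $z_s=\theta+\xi_s$ for $s\le n$, where the $\xi_s$ are independent standard Gaussians. The adversary makes at most $n$ {\em attacks} and uses one row in each. It keeps a {\em record} $\Pi_t$, consisting of $h_1,\dots,h_t$ and one value $W_s$ for each attack so far. The record determines a set $Q$ of {\em abandoned} experts, initially empty.

Suppose that $s-1<n$ attacks precede round $t$. Let
$$Y=\{i\notin Q:z_s(i)\ge\tau\},$$
and apply Lemma~\ref{lem:disguise} to the law of $Y$ given $\Pi_{t-1}$. The {\em candidate} example $(x,y)$ has a uniform label $y$, with $x(i)=y$ for $i\in\hat Y$ and $x(i)=-y$ otherwise.
\begin{itemize}
\item If $\Pr[h_t(x)\ne y\mid\Pi_{t-1}]\ge1/4$, the adversary attacks. It sends the candidate, records $W_s=W(Y)$, and adds the core $F_{W_s}$ to $Q$.
\item Otherwise the round is {\em idle}. The adversary sends a dummy, and $z_s$ stays unused.
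\end{itemize}
After $n$ attacks it sends only dummies.

The conditional laws here are taken over $\theta$, the rows and all coins, and they depend only on the rules for earlier rounds. So the strategy is well defined, and it is a fixed table indexed by records. In particular, the decision to attack is a function of the record, and the example of attack $s$ depends only on the record, on $z_s$, and on fresh coins.

Let $\Pi=\Pi_T$, and from now on let $Q$ be the final abandoned set and $\bar q=\Ex|Q|$. There are finitely many records. The run depends on $\theta$ only through the rows, so for each possible record $\Pr[\Pi\mid\theta]$ is a positive smooth function of $\theta$ with bounded gradient. Differentiating the density of the rows gives
\begin{equation}
\label{eq:score}
g:=\nabla_\theta\ln\Pr[\Pi\mid\theta]=\Ex\Big[\sum_s\xi_s\ \Big|\ \theta,\Pi\Big].
\end{equation}
Let $J=\Ex\|g\|^2$. Lemma~\ref{lem:fisher}, in Section~\ref{sec:fisher} below, shows that $\sqrt J\le\sqrt{5(\lambda\bar q+n)}+7\eps n$. Since $n\le B$ and $\eps^2n^2\le B$, it follows that
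\begin{equation}
\label{eq:J}
J\le10\lambda\bar q+108B .
\end{equation}

\paragraph{Few Experts Are Abandoned.}
Each $i\in Q$ has $z_s(i)\ge\tau$ for some $s$, and so $\theta(i)\ge\tau/2-\sum_s(\xi_s(i)-\tau/2)_+$. Also $\Ex(\xi_s(i)-\tau/2)_+\le e^{-\tau^2/8}=N^{-2}$. Integration by parts for each record, followed by Cauchy--Schwarz, gives
$$\frac{\tau\bar q}2-1\le\Ex\sum_{i\in Q}\theta(i)=\sigma^2\,\Ex\sum_{i\in Q}g(i)\le\sigma^2\sqrt{\bar qJ}\le\tau\left(0.2\,\bar q+0.65\sqrt{\bar qB}\right).$$
The last step uses~\eqref{eq:J}, the choice of $\sigma$, and $\lambda\ge1$. Since $\tau,B\ge1$, we get $0.3\,\bar q\le B+0.65\sqrt{\bar qB}$. Hence $\bar q\le11B$ and $J=O(\lambda B)$.

By Markov's inequality, $|Q|<pN/2$ with probability $1-o(1)$. With probability $1-o(1)$, at least $pN/2$ experts have $\theta(i)\ge2\tau$, and all $\xi_s(i)\ge-\tau$. On these events some expert lies in $Y\setminus F_{W_s}$ at every attack, and the stream is realizable.

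\paragraph{Few Rounds Are Idle.}
Condition on a value of $\Pi_{t-1}$ for which round $t$ is idle. The candidate is within total variation $0.1$ of a uniform example, so an independent copy of $h_t$ would mislabel it with probability at least $0.4$. The actual $h_t$ does so with probability less than $1/4$. By Pinsker's inequality, the mutual information between $h_t$ and the candidate is at least $2(0.15)^2>1/25$. These two are independent given $\theta$, because $z_s$ is unused. Hence the mutual information between $h_t$ and $\theta$ is also at least $1/25$.

The chain rule, and the log-Sobolev inequality summed over records, now give
$$\tfrac1{25}\,\Ex[\text{number of idle rounds}]\le I(\theta;\Pi)\le\sigma^2J/2=O(\sigma^2\lambda B)=o(N).$$
If there are fewer than $n$ attacks, at least $T-n\ge N/2$ rounds are idle. So all $n$ attacks take place with probability $1-o(1)$.

\paragraph{Conclusion.}
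Each attack causes a mistake with conditional probability at least $1/4$, so the attacks cause at least $(1/4-o(1))n$ expected mistakes. To make the adversary realizable, let it switch to dummies for good if its next example would leave no consistent expert. This changes the run with probability $o(1)$. As there are at most $n$ attacks, it loses only $o(n)$ of these mistakes in expectation.
\end{proof}

\subsection{Adaptive Adversaries: Disguising the Examples}
\label{sec:disguise}

A random set $Y$ is {\em $\kappa$-spread} if $\Pr[E\subseteq Y]\le\kappa^{|E|}$ for every set $E$. We use the spread lemma in its form for general distributions, for which see also~\cite{MNSZ22}.

\begin{fact}[Spread Lemma~\cite{ALWZ21,FKNP21}]
\label{fact:spread}
There is a constant $c_0>0$ such that, for $N\ge2$, if a random subset $Y$ of $[N]$ is $(c_0/\ln N)$-spread, then a uniformly random subset of $[N]$ contains a set in the support of $Y$ with probability at least $0.9$.
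\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:disguise}]
Put $\kappa=c_0/(10\ln N)$ and $\lambda=\ln(1/\kappa)$. We partition the support of $Y$ greedily, as in~\cite{GPW17}. Let $\mathcal R_j$ be the family of sets not yet assigned at step $j$. Choose an inclusion-maximal $F_j$ with
$$\Pr[F_j\subseteq Y\mid Y\in\mathcal R_j]\ge\kappa^{|F_j|};$$
one exists because the empty set qualifies. Set $W=j$ on the members of $\mathcal R_j$ that contain $F_j$. Then $\Pr[W=j]\ge\kappa^{|F_j|}\Pr[W\ge j]$, so
$$H(W)\le\lambda\,\Ex|F_W|+\sum_j\Pr[W=j]\ln\frac1{\Pr[W\ge j]}\le\lambda\,\Ex|F_W|+\int_0^1\ln\frac1u\,du .$$
This is Item~1.

Now condition on $W=j$. By maximality of $F_j$, the set $Y'=Y\setminus F_j$ is $\kappa$-spread. Let $U$ be a uniformly random subset of $[N]$. By the max-flow min-cut theorem, $Y'$ and $U$ can be coupled so that
$$\Pr[Y'\not\subseteq U]=\max_{\mathcal A}\big(\Pr[Y'\in\mathcal A]-\Pr[U\text{ contains a member of }\mathcal A]\big),$$
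where $\mathcal A$ ranges over families of sets. If $\Pr[Y'\in\mathcal A]\le0.1$, the difference is at most $0.1$. Otherwise $Y'$ conditioned on $\mathcal A$ is $10\kappa$-spread, and the difference is at most $0.1$ by Fact~\ref{fact:spread}. Draw $U$ given $Y'$ from this coupling and put $\hat Y=U\cup Y'$. Items~2 and~3 follow.
\end{proof}

\subsection{Adaptive Adversaries: Bounding the Information in the Record}
\label{sec:fisher}

A row affects the record in two ways. It determines $W_s$, which is not private but has small entropy. It also determines one example, which the learner treats privately. We split the noise in each row accordingly.

\begin{lemma}
\label{lem:fisher}
For the adversary constructed in the proof of Theorem~\ref{thm:ad}, before its final modification,
$$\sqrt J\le\sqrt{5(\lambda\bar q+n)}+7\eps n .$$
\end{lemma}

\begin{proof}
Let $\mathcal G_s$ be generated by $\theta$, by $z_1,\dots,z_{s-1}$, and by the record just before attack $s$ (the final record if there is no such attack). Given $\mathcal G_s$, the vector $\xi_s$ is standard Gaussian.

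If attack $s$ occurs, let $\mu_s$ be the law of $\xi_s$ given $\mathcal G_s$ and $W_s$. Let $u_s$ be its mean, and let $P_s$ be the orthogonal projection onto the span of its covariance eigenvectors with eigenvalue above $4$. Write $\xi_s=a_s+b_s$, where
$$a_s=u_s+P_s(\xi_s-u_s),\qquad b_s=(\Id-P_s)(\xi_s-u_s).$$
If attack $s$ does not occur, put $a_s=b_s=0$; an unused row contributes nothing to~\eqref{eq:score}. With $v_s=\Ex[b_s\mid\theta,\Pi]$ we obtain
\begin{equation}
\label{eq:split}
\sqrt J\le\Big\|\sum_sa_s\Big\|_{L^2}+\sum_s\|v_s\|_{L^2} .
\end{equation}

\paragraph{Bounding the First Term.}
The vector $a_s$ is $\mathcal G_{s+1}$-measurable and $\Ex[a_s\mid\mathcal G_s]=0$, so the $a_s$ are orthogonal. For $\alpha\ge4$ we have $\alpha-1-\ln\alpha\ge0.4\alpha$. When attack $s$ occurs, $\mu_s$ is a standard Gaussian conditioned on the value of $W_s$, so Fact~\ref{fact:kl} gives
$$\Ex\big[\|a_s\|^2\mid\mathcal G_s,W_s\big]\le5\DKL(\mu_s\|\N(0,\Id))=5\ln\frac1{\Pr[W_s\mid\mathcal G_s]} .$$
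The entropy of $W_s$ given $\mathcal G_s$ is at most its entropy given the preceding record alone, which is bounded by Lemma~\ref{lem:disguise}. The cores are disjoint and their union is $Q$. Summing over $s$ gives $\Ex\|\sum_sa_s\|^2\le5(\lambda\bar q+n)$.

\paragraph{Bounding the Second Term.}
Fix $s$. If attack $s$ occurs, let $\xi'_s$ be a fresh draw from $\mu_s$, not used in the run, and put $b'_s=(\Id-P_s)(\xi'_s-u_s)$. Otherwise put $b'_s=0$. Let
$$A=\langle v_s,b_s\rangle,\qquad A'=\langle v_s,b'_s\rangle,\qquad V=\|v_s\|_{L^2}.$$
Then $\Ex A=V^2$. Given the whole run, $b'_s$ has mean zero and covariance at most $4\,\Id$. So $\Ex A'=0$ and $\Ex|A'|\le2V$.

We claim that $A$ and $A'$ are $(\eps,\delta)$-indistinguishable. In the privacy game, let the adversary follow its strategy, except that at attack $s$ it submits two examples, built with independent coins from $\theta+\xi_s$ and from $\theta+\xi'_s$. Both rows give the same $W_s$. Its later moves use only the record and later rows, so it need not know which world it is in. It finally computes $\langle v_s,b_s\rangle$ from its view, with $v_s$ regarded as a fixed function of $(\theta,\Pi)$. In world $0$ the result is distributed as $A$. In world $1$ it is distributed as $A'$, because $\xi_s$ and $\xi'_s$ are exchangeable given $\mathcal G_s$ and $W_s$. This proves the claim.

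By Jensen's inequality, $\|v_s\|_{L^4}\le\|b_s\|_{L^4}=\|b'_s\|_{L^4}\le2\|\xi_s\|_{L^4}\le2(3N^2)^{1/4}$. Hence $\|A\|_{L^2},\|A'\|_{L^2}\le7N$. The $L^2$ case of Lemma~\ref{lem:compare}, with $\delta\le\eps^4/N^2$, gives
$$V^2\le4\eps V+14\sqrt\delta\,N\le4\eps V+14\eps^2 .$$
Thus $V\le7\eps$. Substituting both bounds into~\eqref{eq:split} proves the lemma.
\end{proof}

\end{document}
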